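\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CO}{\mathcal O}\newcommand{\CL}{\mathcal L}\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}\newcommand{\CI}{\mathcal I}\newcommand{\CX}{\mathcal X}
\newcommand{\CH}{\mathcal H}\newcommand{\CE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\title{Integral points on curves over finitely generated domains: Effectivity and decidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We make the Siegel--Lang theorem effective for curves of every genus over every finitely generated domain of characteristic zero. We then show that Hilbert's tenth problem in two unknowns is decidable over every such domain that is integrally closed, and undecidable over a certain finitely generated subring of $\Z[T]$.
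\end{abstract}

\section{Introduction}

The purpose of this paper is to compute the integral points of curves over finitely generated domains. Our application is to Hilbert's tenth problem in two unknowns over such rings.

Let $A$ be a finitely generated domain of characteristic zero with fraction field $K$. Let $C\subset\A^n_K$ be a closed, geometrically irreducible curve, and $\bar C$ its smooth projective model.

\begin{definition}
Let $g$ be the genus of $\bar C$ and $\nu$ the number of its geometric points at infinity. We call $C$ \textbf{hyperbolic} if $g\geq1$ or $\nu\geq3$.
\end{definition}

Extending the work of Siegel \cite{Sie29} and Mahler, Lang proved the following:

\begin{theorem}[\cite{Lan60}]
If $C$ is hyperbolic, then $C(A):=C(K)\cap A^n$ is finite.
\end{theorem}

His proof gives no way of finding $C(A)$. Gy\H{o}ry \cite{Gyo83} obtained effective results for certain equations and certain domains by specializing to number fields. The restriction on the domain was later removed:

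\begin{theorem}[\cite{EG13}, \cite{BEG14}]\label{known}
For every $A$, one can determine all solutions of a unit equation $ax+by=c$ with $abc\neq0$. The same holds for Thue equations of degree at least $3$, and for hyperelliptic and superelliptic equations of positive genus, provided the defining form or polynomial has nonzero discriminant.
\end{theorem}

The restriction on the curve comes from Baker's method. In the general form given by Bilu \cite{Bil95}, the method needs two independent units on an \'etale cover of the affine curve. It applies in genus one \cite{BC70}. However, Landesman and Poonen \cite{LP23} show that every complex curve of genus at least two can be punctured so that no connected finite \'etale cover has a nonconstant unit. We know of no published unconditional algorithm that covers all curves.

Our main result restricts neither the curve nor the domain. Here $A$ is given by a finite presentation over $\Z$, and $C$ by equations.

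\begin{theorem}\label{main}
There is an algorithm which, given a finitely generated domain $A$ of characteristic zero and a hyperbolic curve $C\subset\A^n_K$, lists the set $C(A)$.
\end{theorem}

The remaining curves are rational and may have infinitely many integral points. Deciding whether they have any turns out to depend on the ring.

\begin{theorem}\label{decidable}
There is an algorithm which, given an integrally closed, finitely generated domain $A$ of characteristic zero and $f\in A[X,Y]$, decides whether $f$ has a zero in $A^2$.
\end{theorem}

\begin{theorem}\label{undecidable}
There is a finitely generated subring $A\subset\Z[T]$ for which no algorithm decides whether a quadratic polynomial in $A[X,Y]$ has a zero in $A^2$.
\end{theorem}

We do not estimate running times. For an account of the effective theory over finitely generated domains, see \cite{EG22}.

\subsection{Summary}

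Two points at infinity need not define a unit on $C$. They always define a map to an extension $G$ of the Jacobian by $\Gm$. Section \ref{recollections} collects what we need about such groups.

In Section \ref{proximity} we show, effectively, that an integral point of $G$ with large toric height is not very close to the origin. No Mordell--Weil generators are used. We divide the point by a large power of an $S$-unit, so that its toric height becomes small compared with its abelian height. We then interpolate to an order much larger than the degree in the abelian direction.

Several devices in that section are borrowed. The reduction to a single $S$-unit is that of Bombieri \cite{Bom93} and Bilu--Bugeaud \cite{BB00}. The toric height is Bertrand's relative height \cite{Ber95}; the two parts of the height are also estimated separately, on a finitely generated subgroup, in the recent preprint \cite{ML26}. We use Laurent's interpolation determinants \cite{Lau94}, a zero estimate modelled on those of Philippon \cite{Phi86} and Nakamaye \cite{Nak07}, and a variant of the extremal subgroup of Philippon--Waldschmidt \cite{PW88}.

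In Section \ref{points} we prove Theorem \ref{main} by induction on the transcendence degree. The induction combines specialization, as in \cite{Gyo83}, with a logarithmic form of Grauert's argument \cite{Gra65}. Section \ref{hilbert} proves Theorems \ref{decidable} and \ref{undecidable}.

\subsection{Notation}

For a place $u$ of a number field $k$, we let $|\cdot|_u$ extend the usual absolute value of $\Q_u$. We put $n_u=[k_u:\Q_u]$ and $\ell_u(\beta)=n_u\log|\beta|_u$ for $\beta\in k^\times$. Heights and local heights are relative to $k$. A set $S$ of places is always finite and contains the archimedean places.

\section{Recollections on effectivity and semiabelian varieties}\label{recollections}

\subsection{Effective constructions}

Linear systems over $A$ can be solved \cite{Asc04}. In particular, one can decide whether an element of a finite extension of $K$ lies in $A$. Primary decompositions and integral closures are computable \cite{GTZ88,dJ98}. So are factorizations over finitely generated fields, smooth models of curves and surfaces in characteristic zero, Riemann--Roch spaces, and Jacobians \cite{And02}. The bounded functions in the theory of local and global heights have computable bounds; see \cite[Chapters 2 and 9]{BG06}. Finally, an algebraic object that is known to exist, and whose defining property can be checked, can be found by enumeration.

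\subsection{Extensions by $\Gm$}\label{extensions}

Let $J$ be an abelian variety of dimension $g\geq0$ over a number field $k$, and let $L\in\mathrm{Pic}^0(J)$. Let $\pi:G\to J$ be the complement of the zero section of $L$. Choosing a point $0\in G(k)$ above the origin makes $G$ a commutative extension of $J$ by $\Gm$. We write its group law additively, and the action of $y\in\Gm$ as $y\cdot P$.

The canonical metrics on $L$ satisfy
\[
\|P+Q\|_u=\|P\|_u\|Q\|_u,\qquad \|y\cdot P\|_u=|y|_u\|P\|_u .
\]
Put $\ell_u(P)=n_u\log\|P\|_u$. Fix a symmetric very ample bundle $M$ on $J$, with N\'eron--Tate height $\hat h$. The sum $-\sum_u\ell_u(P)$ is the canonical height of $\pi P$ with respect to $L$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{sqrt}
\Big|\sum_u\ell_u(P)\Big|\ll\hat h(\pi P)^{1/2}.
\end{equation}

An element of $H^0(J,M^a\otimes L^{-i})$ defines a section $\theta$ of $\pi^*M^a$ with $\theta(y\cdot P)=y^i\theta(P)$. We say that $\theta$ has \textbf{weight} $i$. For each $i\geq0$ fix a nonzero section $\theta_i$ of $\pi^*M$ of weight $i$; it exists because $M\otimes L^{-i}$ is ample. Fix also $x_0,\dots,x_g\in H^0(J,M)$ without common zero and with $x_0(0)\neq0$. These define a finite surjection $J\to\PP^g$, so their monomials of any given degree are linearly independent. Give $M$ an adelic metric with $\|x_0\|_u\leq1$ for all $u$.

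Choose algebraic local parameters $z=(z_1,\dots,z_{g+1})$ at $0\in G$. Let $Q(z)$ be the corresponding parametrization, which is analytic near $z=0$ at every place.

By the theorem of the cube, the tensor product of the pullbacks of $M$ under addition and subtraction is $M^2\boxtimes M^2$. For a section $\theta$ of $\pi^*M$ of weight $i$ we may thus define a rational function on $G\times G$ by
\[
[\theta](P,Q)=\frac{\theta(P+Q)\,x_0(P-Q)}{x_0(P)^2\,x_0(Q)^2}.
\]
It is regular where $x_0(P)x_0(Q)\neq0$, and
\begin{equation}\label{bracket}
[\theta](P,Q)=[x_0](P,Q)\cdot\frac{\theta}{x_0}(P+Q).
\end{equation}
Moreover $[x_0](P,0)\neq0$ whenever $x_0(P)\neq0$.

\begin{lemma}\label{expansion}
There are computable numbers $a_u\geq1$, depending on $\theta$ and almost all equal to $1$, with the following property. For $P\in G(k)$ with $x_0(P)\neq0$, the coefficient of $z^\alpha$ in $[\theta](P,Q(z))$ has $u$-adic absolute value at most
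\[
a_u^{1+|\alpha|}\,\|P\|_u^{\,i}\,\|x_0(P)\|_u^{-2}.
\]
\end{lemma}

\begin{proof}
By the K\"unneth formula, the numerator of $[\theta]$ is a finite sum of products $\theta'(P)\theta''(Q)$, where $\theta',\theta''\in H^0(J,M^2\otimes L^{-i})$. The ratio $\|\theta'(P)\|_u/\|P\|_u^i$ is bounded, and is at most $1$ for almost all $u$. The functions $\theta''/x_0^2$ are regular at $0$, so Eisenstein's theorem bounds their Taylor coefficients.
\end{proof}

\subsection{Approximation by units}

\begin{lemma}\label{dirichlet}
Let $v\in S$ and $0<\eps<1$. There is a computable $b_0$ with the following property. For every $(w_u)\in\R^S$ with $\sum w_u=0$ and $w_v=0$, there are an integer $1\leq b\leq b_0$ and an $S$-unit $\beta$ such that
\[
\sum_{u\in S}|\ell_u(\beta)-bw_u|\leq\eps,\qquad|\beta-1|_v\leq\eps .
\]
\end{lemma}

\begin{proof}
If $v$ is archimedean, let $\beta_1,\dots,\beta_r$ be fundamental $S$-units. If $v$ is finite, let them be powers of fundamental $(S\setminus\{v\})$-units, chosen so that $|\beta_i-1|_v\leq\eps$. In both cases $w_u=\sum_i a_i\ell_u(\beta_i)$ for some real $a_i$.

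Given $\delta>0$, Dirichlet's theorem provides $b$, bounded in terms of $\delta$ and $r$, such that each $ba_i$ is within $\delta$ of an integer $b_i$. For archimedean $v$ we also require $b\sum a_i\arg_v(\beta_i)/2\pi$ to be within $\delta$ of an integer. For small $\delta$, the unit $\beta=\prod\beta_i^{b_i}$ has both properties.
\end{proof}

\section{Units and proximity to the origin}\label{proximity}

We keep the setting of Section \ref{extensions}.

\begin{theorem}\label{approx}
Let $v\in S$ and $c_0\geq1$. There is a computable $h_0$ with the following property. Let $P\in G(k)$, put $h=\sum_{u\in S}|\ell_u(P)|$, and assume that
\begin{enumerate}
\item $\sum_{u\notin S}|\ell_u(P)|\leq c_0$,
\item $\hat h(\pi P)\leq c_0h$, and
\item $P=Q(z)$ in $G(k_v)$ for some $z$ with $\max_i|z_i|_v\leq e^{-h/c_0}$.
\end{enumerate}
Then $h\leq h_0$.
\end{theorem}

We fix a large integer $q$, assume that $h$ is large in terms of $q$, and obtain a contradiction by letting an integer $D$ tend to infinity. Constants implied by $\ll$ and $O(\cdot)$ are independent of $q$, $P$ and $D$. The symbol $c_q$ denotes a constant that may also depend on $q$. All these constants are computable, and so are the lower bounds imposed on $q$ and $h$.

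\subsection{The parameters}

Put $\eps=q^{-7g-9}$. By \eqref{sqrt} and the hypotheses, $|\sum_{u\in S}\ell_u(P)|\ll\sqrt h$ and $|\ell_v(P)|\ll1$. Hence $\ell_u(P)=hw_u+O(\sqrt h)$ for $u\in S$, where $(w_u)$ is as in Lemma \ref{dirichlet} and $\sum|w_u|=1$. Take $b$ and $\beta$ from that lemma, and put $m=\lceil h/b\rceil$. For large $h$,
\begin{equation}\label{reduced}
h\leq mb\leq2h,\qquad 0<\sum_u|\ell_u(\beta)|\leq2b,\qquad
\sum_u|\ell_u(P)-m\ell_u(\beta)|\leq2\eps m .
\end{equation}
In particular $\beta$ is not a root of unity.

If $V\subset G_{\bar k}$ is a complete irreducible subvariety, then $\pi|_V$ is finite. Its degree $\deg V$ with respect to $\pi^*M$ is thus a positive integer. Let $\rho$ be the minimum of $q^{7(g-\dim V)}\deg V$ over all such $V$. Since points are allowed, $1\leq\rho\leq q^{7g}$; we never need to compute $\rho$. Set
\[
T_1=q^7D,\quad U=mbT_1,\quad T_2=U/q,\quad D_1=\rho q^5bT_1,\quad D_2=q^3mD,
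\]
and $\Omega=\rho D^gT_1U$. Then
\begin{equation}\label{sizes}
D^gD_1D_2=q\Omega,\qquad mD_1=\rho q^5U,\qquad\min(D_1,D_2)\geq\rho q^5T_1,
\end{equation}
the last because $h$ is large. For every complete $V$ we have
\begin{equation}\label{extremal}
T_1^{\,g-\dim V}D^{\dim V}\deg V\geq\rho D^g,
\end{equation}
with equality for some $V=V_0$.

Let $\CG=G\times\Gm$, with coordinate $y$ on the second factor. Let $W\subset\CG$ be the image of the homomorphism $w(y)=(y^{-m}\cdot0,\,y)$, and put $\gamma=(P,1)+w(\beta)$. Write $i_0=D_1/D=\rho q^{12}b$. Let $\CF$ be the $k$-span of the monomials
\begin{equation}\label{monomials}
F=\Theta\,y^l,\qquad\Theta=x_0^{a_0}\cdots x_g^{a_g}\,\theta_{i_0}^{\,p}\,\theta_r,
\end{equation}
where
\[
0\leq p<D/2,\qquad0\leq r<i_0,\qquad a_0+\dots+a_g=D-1-p,\qquad0\leq l<D_2.
\]
Each $\Theta$ is a product of $D$ sections from a finite list depending only on $q$. Its weight $i=pi_0+r<D_1$ determines $p$ and $r$. The monomials are therefore linearly independent, and their number $N$ satisfies
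\begin{equation}\label{count}
q\Omega\ll N\ll q\Omega .
\end{equation}

\subsection{A zero estimate}

Let $\partial_0$ be a nonzero invariant vector field tangent to $W$, and let $\partial_1,\dots,\partial_{g+1}$ be a basis of those tangent to $G\times\{1\}$. Give the operator $\partial_0^\tau\partial_1^{\alpha_1}\cdots\partial_{g+1}^{\alpha_{g+1}}$ the \textbf{size} $\tau/T_2+|\alpha|/T_1$. The \textbf{index} of a section at a point is the least size of a derivative that is nonzero there. It does not depend on the local trivialization.

\begin{lemma}\label{zero}
No nonzero $F\in\CF$ has index at least $1$ at all the points $j\gamma$, $0\leq j<q^3$.
\end{lemma}

\begin{proof}
Suppose that $F$ does. We work over $\mathbb C$ and put $d=\dim\CG=g+2$.

\medskip\noindent\textbf{Step 1: The compactification.} The group $\CG$ acts on $\bar\CG=\PP(\CO\oplus L)\times\PP^1$, so translations and invariant vector fields extend to it. The two boundary sections of $\PP(\CO\oplus L)$ are disjoint and have the same numerical class $\xi$. Hence $\xi$ is nef and $\xi^2=0$. Let $\mu$ and $\eta$ be the classes pulled back from $M$ and $\CO_{\PP^1}(1)$. Then $\mu+\xi+\eta$ is ample, and $F$ is a section of a line bundle
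\[
\CL\equiv D\mu+D_1\xi+D_2\eta,\qquad\text{with }\ \CL^d\ll q\Omega .
\]

\medskip\noindent\textbf{Step 2: An obstructing subvariety.} Put $s=\lfloor(q^3-1)/d\rfloor$, and let $F_j$ be the pullback of $F$ under translation by $j\gamma$. For $1\leq i\leq d+1$, let $Z_i\subset\CG$ be the closed set where all $F_j$ with $0\leq j\leq(i-1)s$ have index at least $i/(d+1)$. Then
\[
\CG\neq Z_1\supset\dots\supset Z_{d+1}\ni0 .
\]
So $\dim Z_i=\dim Z_{i+1}=:e$ for some $i$. Let $V$ be a component of $Z_{i+1}$ of dimension $e$, and put $c=d-e\geq1$. Each translate $V'=V+j\gamma$ with $0\leq j\leq s$ is a component of $Z_i$.

Let $\CI$ be the ideal sheaf on $\bar\CG$ generated by the derivatives of size less than $i/(d+1)$ of the $F_j$, for $0\leq j\leq(i-1)s$. It cuts out $Z_i$ in $\CG$. Its elements have index at least $1/(d+1)$ along each $V'$.

At a general point of $V'$, choose $c$ of the fields $\partial_0,\dots,\partial_{g+1}$ that span a complement to the tangent space. We can include $\partial_0$ unless $V$ is $W$-stable. The Samuel multiplicity $\operatorname{mult}(V')$ of $\CI$ along $V'$ equals that of the restriction of $\CI$ to the analytic slice spanned by these fields. In exponential coordinates, this restriction lies in the monomial ideal of functions of index at least $1/(d+1)$. Hence
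\begin{equation}\label{mult}
\operatorname{mult}(V')\gg
\begin{cases}T_1^{\,c}&\text{if $V$ is $W$-stable,}\\ T_2T_1^{\,c-1}&\text{otherwise.}\end{cases}
\end{equation}

\medskip\noindent\textbf{Step 3: B\'ezout's inequality.} Let $E$ be the exceptional divisor of the blow-up of $\CI$. We claim that $\CL-E$ is nef. Given an irreducible curve in the blow-up, consider the generators of $\CI$ as local sections of $\CO(-E)$. Choose one of least size that does not vanish identically on the curve. By Leibniz's rule, it restricts to a global section of $\CL'(-E)$ on the curve, where $\CL'\equiv\CL$ is a translate of $\CL$. This proves the claim.

It follows that
\[
\CL^d\geq\CL^d-(\CL-E)^d=\sum_{a=0}^{d-1}E\cdot\CL^a\cdot(\CL-E)^{d-1-a},
\]
and every component of $E$ contributes nonnegatively to every term. In the term $a=e$, the components lying over the closure $\bar V'$ and dominating it contribute $\operatorname{mult}(V')\,(\CL^e\cdot\bar V')$; see \cite[\S4.3]{Ful98}. Summing over the distinct translates gives
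\begin{equation}\label{bezout}
\sum_{V'}\operatorname{mult}(V')\,(\CL^e\cdot\bar V')\ll q\Omega .
\end{equation}
For large $q$ we contradict this in each of three cases.

\medskip\noindent\textbf{Case 1: $V$ is $W$-stable.} A general fiber of $V$ over its image in $J$ has dimension $1$ or $2$. In the first case it is a union of translates of $W$, each of $\xi$-degree $m$, so $\CL^e\cdot\bar V\geq mD_1D^{e-1}$. In the second case $\CL^e\cdot\bar V\geq D_1D_2D^{e-2}\geq mD_1D^{e-1}$. By \eqref{mult} and \eqref{sizes}, the sum in \eqref{bezout} is
\[
\gg T_1^{\,c}D^{e-1}mD_1\geq T_1D^g\rho q^5U=q^5\Omega .
\]

\medskip\noindent\textbf{Case 2: $V$ is neither $W$-stable nor complete.} Then $\bar V$ meets the boundary, so $(\xi+\eta)\cdot(\mu+\xi+\eta)^{e-1}\cdot\bar V\geq1$. Hence $\CL^e\cdot\bar V\geq\min(D_1,D_2)D^{e-1}$. The sum is
\[
\gg T_2T_1^{\,c-1}D^{e-1}\rho q^5T_1\geq q^4\Omega .
\]

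\medskip\noindent\textbf{Case 3: $V$ is complete.} Then $y$ is constant on $V$, so we may view $V$ as a subvariety of $G$. The $s+1$ translates are distinct, because $\beta$ is not a root of unity. By \eqref{mult} and \eqref{extremal}, the sum is
\[
\gg q^3T_2T_1^{\,g+1-e}D^e\deg V\geq q^2\Omega .\qedhere
\]
\end{proof}

\subsection{Conditions at the origin}

For $F\in\CF$ define
\[
f_F(z,\zeta)=(F/x_0^D)\big((Q(z),1)+w(1+\zeta)\big)\in k[[z,\zeta]].
\]
For a monomial \eqref{monomials} of weight $i$, this is $(\Theta/x_0^D)(Q(z))\,(1+\zeta)^\omega$, where
\[
\omega=l-mi,\qquad|\omega|\leq\rho q^5U .
\]
Let $\CF_0$ be the space of $F\in\CF$ with $f_F\in(z)^{2T_1}+(\zeta)^{2U}$.

\begin{lemma}\label{rank}
For large $D$, the codimension of $\CF_0$ in $\CF$ is at most $N/2$.
\end{lemma}

\begin{proof}
We may extend scalars to $\bar k$. Translate $V_0$ so that $0$ is a smooth point of it, and put $e=\dim V_0$. Choose $g+1-e$ invariant fields on $G$ that span a complement to the tangent space of $V_0$ at $0$.

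The coefficient of $\zeta^\tau$ in $f_F$ is the expansion of $F^{(\tau)}/x_0^D$, where $F^{(\tau)}$ is a section of $\pi^*M^D$ depending linearly on $F$. It lies in $(z)^{2T_1}$ if all derivatives of $F^{(\tau)}$ of order less than $2T_1$ along the chosen fields vanish on $V_0$.

Impose these conditions by increasing order. Once the earlier derivatives vanish on $V_0$, the next one is a global section of $\pi^*M^D|_{V_0}$. For large $D$, such sections form a space of dimension at most $2D^e\deg V_0$. Since $V_0$ gives equality in \eqref{extremal}, the codimension is at most
\[
2U\cdot(2T_1)^{g+1-e}\cdot2D^e\deg V_0\ll\Omega .
\]
By \eqref{count}, this is at most $N/2$ when $q$ is large.
\end{proof}

\subsection{The determinant}

\begin{proof}[Proof of Theorem \ref{approx}]
For $0\leq j<q^3$ we have $jP=Q(z^{(j)})$ in $G(k_v)$, where the coordinates of $z^{(j)}$ are at most $c_qe^{-h/c_0}$ in absolute value. In particular $x_0(jP)\neq0$.

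For a monomial \eqref{monomials}, let $[\Theta]$ be the product of the brackets of the $D$ factors of $\Theta$. Form the matrix whose columns are indexed by the monomials, whose rows are indexed by triples $(j,\alpha,\tau)$ with
\[
0\leq j<q^3,\qquad|\alpha|<T_1,\qquad0\leq\tau<T_2,
\]
and whose entries are
\begin{equation}\label{entry}
\Big(\text{coefficient of $z^\alpha$ in }[\Theta](jP,Q(z))\Big)\cdot\beta^{j\omega}\cdot\binom\omega\tau\ \in k .
\end{equation}
By \eqref{bracket}, these are the coefficients of $z^\alpha\zeta^\tau$ in
\[
[x_0](jP,Q(z))^D\cdot(F/x_0^D)\big(j\gamma+(Q(z),1)+w(1+\zeta)\big).
\]
The first factor is a unit of $k[[z]]$ independent of $F$. A linear relation among the columns would therefore contradict Lemma \ref{zero}. Choose a nonzero $N\times N$ minor $\Delta$.

\medskip\noindent\textbf{Step 1: The places other than $v$.} We have
\[
\log\Big|\binom\omega\tau\Big|\leq T_2\big(1+\log(1+|\omega|/T_2)\big)\ll\frac{\log q}{q}\,U .
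\]
By Lemma \ref{expansion}, an entry $a$ in a row with first index $j$ satisfies $n_u\log|a|_u\leq B_{u,j}$, where
\[
B_{u,j}=B_u+2Dn_u\log\|x_0(jP)\|_u^{-1}
+q^3D_1|\ell_u(P)-m\ell_u(\beta)|+q^3D_2|\ell_u(\beta)| .
\]
Here $B_u\geq0$ accounts for the constants $a_u$ and, at archimedean places, for the binomial coefficient and the number of terms in the product. Thus $\sum_uB_u\leq c_qD+O(U\log q/q)$. Since $U\geq hD$ and $h$ is large, $c_qD\leq U/q$.

We sum the other three terms over $u$, using hypothesis 2 and \eqref{reduced}. The sums are respectively
\[
\ll Dq^6h\leq U/q,\qquad\leq2\eps\rho q^8U\leq2U/q,\qquad\leq2q^6mbD=2U/q .
\]
All $B_{u,j}$ are nonnegative. Estimating $\Delta$ row by row, we obtain
\begin{equation}\label{away}
\frac1N\sum_{u\neq v}n_u\log|\Delta|_u\leq O\Big(\frac{\log q}{q}\,U+\log N\Big).
\end{equation}

\medskip\noindent\textbf{Step 2: The place $v$.} The first factor of \eqref{entry} is the value at $z'=z^{(j)}$ of the coefficient of $z^\alpha$ in $[\Theta](Q(z'),Q(z))$. Truncate this power series in $z'$ to total degree less than $T_1$. By Cauchy's inequalities on a fixed polydisc, the truncation is at most $c_q^D$ in absolute value. The remainder is at most
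\[
c_q^De^{-T_1h/c_0}\leq c_q^De^{-U/(2c_0)} .
\]

The second factor is $(1+\zeta')^\omega$ at $\zeta'=\beta^j-1$, where $|\zeta'|_v\leq2q^3\eps$. Truncate this series to degree less than $U$. On the disc of radius $4q^3\eps$ the function is bounded by $e^{8q^3\eps|\omega|}\leq e^{8U/q}$. So the truncation is at most $2e^{8U/q}$, and the remainder is at most $2^{1-U}e^{8U/q}$.

Write $\Delta=\det(\mathsf A+\mathsf B)$, where $\mathsf A$ is obtained by truncating both factors. The entries of $\mathsf A$ and $\mathsf B$ are bounded respectively by
\[
\exp\Big(O\Big(\frac{\log q}qU\Big)\Big)\quad\text{and}\quad
\exp\Big(-\frac U{2c_0}+O\Big(\frac{\log q}qU\Big)\Big).
\]
Let $\oplus$ be the formal group law of $G$. By \eqref{bracket},
\[
[\Theta](Q(z'),Q(z))(1+\zeta')^\omega(1+\zeta)^\omega
=[x_0](Q(z'),Q(z))^D\,f_F(z'\oplus z,\ \zeta'+\zeta+\zeta'\zeta).
\]
Each row of $\mathsf A$ is a linear combination of coefficients of this series, of degree less than $2T_1$ in $(z',z)$ and less than $2U$ in $(\zeta',\zeta)$. These coefficients vanish for $F\in\CF_0$. By Lemma \ref{rank}, the rank of $\mathsf A$ is at most $N/2$.

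Expand $\det(\mathsf A+\mathsf B)$ by multilinearity in the rows. Each nonzero term takes at least $N/2$ rows from $\mathsf B$. Therefore
\begin{equation}\label{near}
\frac1N\log|\Delta|_v\leq-\frac U{4c_0}+O\Big(\frac{\log q}q\,U+\log N\Big).
\end{equation}

\medskip\noindent\textbf{Step 3: Conclusion.} As $D\to\infty$ we have $(\log N)/U\to0$. The product formula, together with \eqref{away} and \eqref{near}, gives $1\ll(\log q)/q$. This is false for large $q$.
\end{proof}

\section{Height bounds and integral points}\label{points}

In proving Theorem \ref{main} we may enlarge $A$ within a finite extension of $K$, since membership in $A$ is decidable. The finitely many singular points of $C$ can be tested directly. We regard the other points of $C(K)$ as points of $\bar C(K)$, and write $X_1,\dots,X_n$ for the coordinate functions.

\subsection{Height bounds}

\begin{prop}\label{base}
Theorem \ref{main} holds when $K$ is a number field.
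\end{prop}

\begin{proof}
We may assume that $A$ is the ring of $S$-integers of a number field $k$ over which the points at infinity are rational.

\medskip\noindent\textbf{Case 1: $\nu\geq3$.} Choose distinct points $p_1,p_2,p_3$ at infinity. Take nonnegative local heights $\lambda_{i,u}$ for $p_i$, and put $h_i=\sum_u\lambda_{i,u}$. Each $p_i$ is ample, so $h_i\ll h_j+1$ for all $i,j$. Each $p_i$ is also a pole of some coordinate, so
\begin{equation}\label{integral}
\sum_{u\notin S}\lambda_{i,u}(s)\ll1\qquad(s\in C(A)).
\end{equation}

Let $\iota:\bar C\to J$ be the Albanese map with $\iota(p_3)=0$; thus $J=0$ in genus zero. Choose $L\in\mathrm{Pic}^0(J)$ with $\iota^*L\cong\CO(p_1-p_2)$. The canonical rational section of $\CO(p_1-p_2)$ lifts $\iota$ to a morphism $\phi:\bar C\setminus\{p_1,p_2\}\to G$. We take $\phi(p_3)$ as the origin of $G$. Then
\[
\ell_u(\phi(s))=\lambda_{2,u}(s)-\lambda_{1,u}(s)+O_u(1),\qquad
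\min\big(\lambda_{1,u}(s),\lambda_{2,u}(s)\big)=O_u(1),
\]
with computable bounds that vanish for almost all $u$.

Let $s\in C(A)$ and $P=\phi(s)$. By \eqref{integral}, hypothesis 1 of Theorem \ref{approx} holds, and $h=h_1(s)+h_2(s)+O(1)$. We also have $\hat h(\iota(s))\ll h+1$. Finally, \eqref{integral} gives a place $v\in S$ with $\lambda_{3,v}(s)\geq h_3(s)/|S|-O(1)$. Since $\phi$ is regular at $p_3$, hypotheses 2 and 3 hold for large $h$, with a computable $c_0$.

Theorem \ref{approx}, applied for each $v\in S$, now bounds the height of $s$. We can therefore list $C(A)$.

\medskip\noindent\textbf{Case 2: $\nu\leq2$.} Then $g\geq1$. Pulling back multiplication by $2$ on the Jacobian gives a geometrically connected \'etale cover of $\bar C$ of degree $4^g$. It has at least four points at infinity. By the Chevalley--Weil theorem, each point of $\bar C(k)$ lifts to a field of degree at most $4^g$ over $k$, unramified outside a computable set of places. By Hermite's theorem these fields can be listed. We apply the argument of Case 1 to the cover over their compositum, using the pullbacks of the $X_i$.
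\end{proof}

\subsection{Degree bounds}

Now let $K$ have transcendence degree $r\geq1$. Write $K=K_0(B)$, where $K_0$ has transcendence degree $r-1$ and $B$ is a smooth, projective, geometrically connected curve over $K_0$. Let $\Sigma$ be the reduced divisor of poles on $B$ of a finite set of generators of $A$.

\begin{lemma}\label{degree}
There is a computable $e$ such that every coordinate of every point of $C(A)$ lies in $H^0(B,\CO(e\Sigma))$.
\end{lemma}

\begin{proof}
It suffices to bound the degrees of the coordinates as functions on $B$. For this we may extend scalars to $\bar K_0$ and enlarge $\Sigma$.

Let $\CX\to B$ be a smooth projective surface with generic fiber $\bar C$. Let $H$ be the reduced divisor at infinity of $\bar C$, and $\CH$ its closure in $\CX$. Enlarge $\Sigma$ so that, over $B^\circ=B\setminus\Sigma$, the fibration is smooth, $\CH$ is \'etale, and $\CX\setminus\CH$ is finite over $\A^n\times B^\circ$. After blowing up above $\Sigma$, the union $\CH'$ of $\CH$ with the fibers over $\Sigma$ has simple normal crossings. Put $\CE=\Omega^1_{\CX}(\log\CH')$.

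A nonsingular point of $C(A)$ defines a section $\sigma:B\to\CX$ with $\sigma^{-1}(\CH')\subset\Sigma$. Pullback of forms gives a nonzero map
\begin{equation}\label{taut}
\sigma^*\CE\longrightarrow\Omega^1_B(\Sigma).
\end{equation}
On the generic fiber we have the Kodaira--Spencer extension
\[
0\to\CO_{\bar C}\to\CE|_{\bar C}\to\Omega^1_{\bar C}(H)\to0,
\]
whose quotient has degree $2g-2+\nu>0$.

\medskip\noindent\textbf{Case 1: The extension does not split.} Every line bundle quotient of $\CE|_{\bar C}$ then has positive degree. Indeed, either it is $\Omega^1_{\bar C}(H)$, or it receives a nonzero map from $\CO_{\bar C}$ that is not an isomorphism. In characteristic zero, a bundle on a curve is ample if all its nonzero quotient bundles have positive degree \cite{Har71}. So $\CE|_{\bar C}$ is ample.

We can therefore find integers $a,a'\geq1$ such that the global sections of $\mathrm{Sym}^a\CE\otimes\CO(a'\Phi-\CH)$ generate this bundle on $\bar C$, where $\Phi$ is a fiber. Under \eqref{taut}, one of them gives a nonzero section of $\Omega^1_B(\Sigma)^{\otimes a}\otimes\sigma^*\CO(a'\Phi-\CH)$. Hence
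\[
\deg\sigma^*\CH\leq a\deg\Omega^1_B(\Sigma)+a' .
\]
The polar divisor of each $X_i$ on $\CX$ is at most a multiple of $\CH$ plus a sum of fibers. This bounds the degree of $X_i\circ\sigma$.

\medskip\noindent\textbf{Case 2: The extension splits.} The moduli map of the pair $(\bar C,H)$ then has zero differential, so the pair is isotrivial. We can find a finite cover $B'\to B$ and an isomorphism, over its function field, with a pair $(\bar C_0,H_0)$ defined over $\bar K_0$.

Our points become maps $\sigma':B'\to\bar C_0$ with $\sigma'^{-1}(H_0)$ contained in a computable finite set $\Sigma'$. If $\sigma'$ is not constant, the Riemann--Hurwitz formula gives
\[
(2g-2+\nu)\deg\sigma'\leq\deg\Omega^1_{B'}(\Sigma').
\]
Each $X_i$ is a fixed sum of products of a rational function on $B'$ and a regular function on $\bar C_0\setminus H_0$. So the degrees of the coordinates are again bounded.
\end{proof}

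\subsection{Specialization}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $r$; the case $r=0$ is Proposition \ref{base}. Let $r\geq1$, take $e$ from Lemma \ref{degree}, and choose equations for $C$ with coefficients in $A$.

For a closed point $p\in B\setminus\Sigma$, let $A_p$ be the image of $A$ in $K_0(p)$. It is a finitely generated domain of characteristic zero and transcendence degree at most $r-1$. Spreading out $\bar C$ and the normalization map of $C$ shows that, for all but finitely many $p$, the specialized equations cut out a hyperbolic curve $C_p$. This condition can be checked for each $p$. We may thus find distinct such points $p_1,\dots,p_t$ with $t>\deg(e\Sigma)$.

By induction we can list each $C_{p_i}(A_{p_i})$. Every point of $C(A)$ specializes into these finite sets. The evaluation map
\[
H^0(B,\CO(e\Sigma))\longrightarrow\bigoplus_{i=1}^tK_0(p_i)
\]
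is $K_0$-linear and injective. Each choice of specializations therefore comes from at most one $n$-tuple of elements of $H^0(B,\CO(e\Sigma))$, which linear algebra finds. It remains to test which of these finitely many tuples lie in $C(A)$.
\end{proof}

\section{Hilbert's tenth problem in two unknowns}\label{hilbert}

\subsection{Units and congruences}

\begin{lemma}\label{units}
\begin{enumerate}
\item The lattice of multiplicative relations among finitely many nonzero elements of a finitely generated field is computable. So is the lattice of relations among finitely many points of an abelian variety over a finitely generated field of characteristic zero.
\item Let $R$ be a finitely generated domain of characteristic zero. One can compute a finitely generated multiplicative group $\Gamma\supset R^\times$ in a finite extension of its fraction field.
\end{enumerate}
\end{lemma}

\begin{proof}
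1. Over a number field, both lattices are generated by vectors of computably bounded length \cite{Mas88}. Over a finite field there is nothing to prove. For elements of a function field in one variable, first compute the relations among their divisors. This reduces the problem to the field of constants, and we conclude by induction.

For an abelian variety, run through its specializations to number fields. For each, compute the relations among the specialized points and test whether they hold before specialization. The search ends by N\'eron's theorem that some specialization is injective \cite[\S11.1]{Ser97}.

2. In transcendence degree zero, take a group of $S$-units. Otherwise write the fraction field as $K_0(B)$, and let $\Sigma$ be the set of poles of the generators of $R$. After extending $K_0$, there is a rational point $p\notin\Sigma$.

Apply part 1 to the Jacobian of $B$ to find functions $u_i$ whose divisors generate the group of principal divisors supported on $\Sigma$. Normalize them by $u_i(p)=1$. Every $t\in R^\times$ then has the form $t(p)\prod u_i^{e_i}$. Here $t(p)$ is a unit of the image of $R$ in $K_0$, and induction applies to that ring.
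\end{proof}

\begin{lemma}\label{balls}
Let $\CO$ be the local ring of an integrally closed, finitely generated domain at a prime of height one, with uniformizer $\varpi$. Let $F$ be a polynomial in one variable over its fraction field. Then $\{t\in\CO:F(t)\in\CO\}$ is a computable finite union of balls $t_0+\varpi^j\CO$.
\end{lemma}

\begin{proof}
If $F$ has integral coefficients, the set is $\CO$. Otherwise $\varpi^aF$ has integral coefficients and nonzero reduction for some $a>0$. Then $t$ must reduce to one of the finitely many roots of this reduction in the residue field. For a lift $t_0$ of each root, repeat the process with $F(t_0+\varpi t)$.

Each substitution raises the least valuation of the nonconstant coefficients. Once these are integral, either $F$ is integral or the reduction considered has no root. So the process ends.
\end{proof}

\subsection{Integrally closed domains}

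\begin{proof}[Proof of Theorem \ref{decidable}]
We may assume that $f$ is nonconstant and irreducible over $K$. If it is not geometrically irreducible, its $K$-points lie in the finite intersection of its geometric components and can be tested. Otherwise it defines a curve $C$, whose singular points we test directly. By Theorem \ref{main} we may assume that $g=0$ and $\nu\leq2$. We shall use that $A$ is the intersection of its localizations at primes of height one.

\medskip\noindent\textbf{Case 1: $\nu=1$.} The point at infinity is $K$-rational, so the normalization of $C$ is $\A^1_K$. Let $t$ be its coordinate; then $X,Y\in K[t]$. The function $t$ is integral over $K[X,Y]$, and after rescaling it is integral over $A[X,Y]$. Thus $t\in A$ at every nonsingular point of $C(A)$. We must decide whether some $t\in A$ has $X(t),Y(t)\in A$.

This is a condition only at the finitely many primes $\mathfrak p$ of height one where a coefficient of $X$ or $Y$ is not integral. By Lemma \ref{balls}, it is a finite disjunction of systems
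\[
t\equiv b_{\mathfrak p}/c_{\mathfrak p}\pmod{\mathfrak p^{j_{\mathfrak p}}A_{\mathfrak p}},
\qquad b_{\mathfrak p}\in A,\quad c_{\mathfrak p}\in A\setminus\mathfrak p .
\]
Each congruence says that $c_{\mathfrak p}t-b_{\mathfrak p}$ lies in a symbolic power of $\mathfrak p$, which primary decomposition computes. Each system is therefore a linear system over $A$, and is decidable.

\medskip\noindent\textbf{Case 2: $\nu=2$.} Over a finite extension $K'$ of $K$, the normalization is $\Gm$, with coordinate $t$ and $X,Y\in K'[t^{\pm1}]$. Choose an integrally closed, finitely generated domain $R\supset A$ with fraction field $K'$, such that $t^{\pm1}$ are integral over $R[X,Y]$. At every nonsingular point of $C(A)$ we then have $t\in R^\times$. Hence $t$ lies in the group $\Gamma=\langle\gamma_1,\dots,\gamma_s\rangle$ of Lemma \ref{units}.

Enlarge $K'$ so that it contains $\Gamma$ and is Galois over $K$. We must decide whether some $t=\prod\gamma_i^{e_i}$ gives a point of $\bar C$ that is $K$-rational and has integral coordinates.

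The Galois group permutes the two points at infinity. Rationality therefore means that $\sigma(t)=c_\sigma t^{\pm1}$ for all $\sigma\in\mathrm{Gal}(K'/K)$, with computable constants $c_\sigma$ and signs. By Lemma \ref{units}, the exponent vectors satisfying these conditions form a computable coset of a subgroup of $\Z^s$, or the empty set.

Integrality is tested at the discrete valuations $v$ of $K'$ above the primes of height one of $A$. It is automatic when the $\gamma_i$ are units at $v$ and the coefficients of $X$ and $Y$ are integral at $v$. Only finitely many $v$ remain. Fix one, with valuation ring $\CO$ and uniformizer $\varpi$.

Each of $t=0$ and $t=\infty$ is a pole of $X$ or $Y$. So integrality confines $v(t)$ to a computable finite set. For each value $a$ in this set, write $t=\varpi^at'$ with $t'\in\CO^\times$. Multiply $X$ and $Y$ by a power of $t'$ to make them polynomials in $t'$, and apply Lemma \ref{balls}. The admissible $t$ then form a computable finite union of cosets $cH$, where $H=\CO^\times$ or $H=1+\varpi^j\CO$ with $j\geq1$.

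The group $K'^\times/H$ has a finite filtration whose successive quotients are $\Z$, the multiplicative group of the residue field, or its additive group. The residue field is finitely generated. Relations in each quotient are thus computable, by Lemma \ref{units} or by linear algebra. Working down the filtration, we compute the relations among $\gamma_1,\dots,\gamma_s,c$ in $K'^\times/H$. This gives the set of exponent vectors with $t\in cH$, which is again a coset or empty.

We have reduced the question to whether one of finitely many intersections of cosets in $\Z^s$ is nonempty. This is decidable.
\end{proof}

\subsection{An undecidable domain}

\begin{proof}[Proof of Theorem \ref{undecidable}]
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat93}, some Diophantine subset of $\Z$ is not recursive. Introduce new unknowns for products and homogenize. We obtain quadratic forms $q_1,\dots,q_r\in\Z[t_0,\dots,t_n]$ for which no algorithm decides, given $a\in\Z$, whether
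\begin{equation}\label{system}
t_0^2=1,\qquad t_0t_1=a,\qquad q_1=\dots=q_r=0
\end{equation}
has an integer solution.

Put $M=2^{n+2}$, $N=3M$ and $e_i=M+2^i$ for $0\leq i\leq n$. The sums $e_i+e_j$ with $i\leq j$ are distinct and lie in $[2M,N)$. Let $V_1\subset\Z[T]$ be the lattice with basis $T^{e_i}$. Let $\Lambda$ be the lattice with basis $T^{2e_i}$ and $2T^{e_i+e_j}$ for $i<j$.

If $t=\sum t_iT^{e_i}\in V_1$, then $t^2\in\Lambda$ has coordinates $t_it_j$. So there is a linear map $\psi:\Lambda\to\Z^{r+2}$ with
\[
\psi(t^2)=(t_0^2,\ t_0t_1,\ q_1,\dots,q_r).
\]
Put $V_2=\ker\psi$ and
\[
A=\Z+T^N(V_1+V_2)+T^{2N}\Z[T].
\]
This is a subring of $\Z[T]$. It is finitely generated, being a finite module over $\Z[T^{2N}]$.

Given $a$, look for $b\in\Lambda$ with $\psi(b)=(1,a,0,\dots,0)$; this is a linear problem. If there is none, \eqref{system} has no solution. Otherwise consider the equation
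\begin{equation}\label{parabola}
T^{2N}\big(X^2-T^NY-T^{2N}b\big)=0,
\end{equation}
whose coefficients lie in $A$.

In any solution in $A^2$, the polynomial $X$ has zero constant term. The elements of $A$ with zero constant term are $X=T^N(t+t')$, with $t\in V_1$ and $t'\in V_2+T^N\Z[T]$. Since $T^M\mid t$ and $T^{2M}\mid t'$, the corresponding value of $Y$ is
\[
Y=T^N\big((t+t')^2-b\big)\equiv T^N(t^2-b)\pmod{T^{2N}\Z[T]}.
\]
It lies in $A$ exactly when $t^2-b\in V_2$, that is, when $\psi(t^2)=\psi(b)$. Hence \eqref{parabola} has a solution in $A^2$ if and only if \eqref{system} has a solution in integers.
\end{proof}

\end{document}
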